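\documentclass[12pt]{article}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\usepackage{amssymb}
\begin{document}
\title{Planar graphs have induced forests on five twelfths of their vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Borodin's acyclic five colour theorem of 1979 implies that a planar graph with $n$ vertices has an
induced forest with at least $2n/5$ vertices. Whether the constant $2/5$ can be increased has been open
since then. We show that it can. From any planar graph with $n \ge 4$ vertices, one can delete at most
$(n-4)/6$ vertices so that the remaining ones can be partitioned into two induced forests. In particular,
there is an induced forest with at least $(5n+4)/12$ vertices. The proof cuts a $4$-coloured triangulation
along induced $4$-cycles, and attaches labels to these cycles that allow the pieces to be treated
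independently. It also shows that a planar graph with $m$ edges and girth $g$ has a feedback vertex set
of size at most $m/g$, as conjectured by Dross, Montassier and Pinlou.
\end{abstract}

\section{Introduction}

A \emph{feedback vertex set} of a graph $G$ is a set of vertices that meets every cycle, so that the other
vertices induce a forest. Let $a(G)$ be the largest number of vertices in an induced forest of $G$.
Albertson and Berman~\cite{AB} conjectured that $a(G) \ge n/2$ for every planar graph with $n$ vertices.
Borodin~\cite{B} proved that planar graphs have proper $5$-colourings in which any two colour classes
induce a forest, and the two largest classes give $a(G) \ge 2n/5$. The conjecture has recently been
disproved, and Jung~\cite{J} gives a family with ratio $15/31$. Better lower bounds are known for
subclasses, such as outerplanar graphs~\cite{H} and triangle-free planar graphs~\cite{S}. For general
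planar graphs, to our knowledge, the constant $2/5$ has never been improved. A recent paper of D'Elia
and Frati~\cite{DF} discusses one possible route to an improvement, through induced outerplanar subgraphs.

A related problem is to partition the vertices into induced forests. Three forests suffice for every planar
graph, but two do not~\cite{CK}. Borodin's theorem gives two disjoint induced forests that cover all but
$n/5$ vertices. Here we reduce this number to $(n-4)/6$. It follows that $a(G) \ge (5n+4)/12$, so
$2/5$ is not the best possible constant. We do not determine the best possible one. Our proof uses the
four colour theorem~\cite{AH,RSST} but not Borodin's theorem.

The starting point is a bound in terms of the girth. Dross, Montassier and Pinlou~\cite{DMP} conjectured
that a planar graph with $m$ edges and girth at least $g$ has a feedback vertex set of size at most $m/g$,
and proved the bound $4m/(3g)$. The case $g=4$ follows from a result of Alon, Mubayi and
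Thomas~\cite{AMT}, and the case $g=5$ is due to Kelly and Liu~\cite{KL}. We derive an edge-weighted form of
the conjecture from Nebesk\'y's formula for the maximum genus~\cite{N}. The connection between maximum genus
and feedback vertex sets is known, see for example~\cite{LR}. We apply the weighted bound to the six
subgraphs induced by two colours in a $4$-colouring. These are bipartite, so the only obstacles to
taking $g=6$ are the cycles of length four. Most of the paper deals with them.

Our treatment of them resembles Diwan's work on precoloured induced cycles~\cite{D}, which in turn builds on
Thomassen's induction~\cite{T}. Diwan calls a colouring of an induced cycle safe if it extends whatever
planar graph is attached to the cycle. He proves safety by imposing boundary conditions and labels that
refer to the actual colours, and that can be passed from one piece to the next when the graph is cut. We
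extend weights rather than colours. Our pieces are bounded by coloured induced
$4$-cycles, each labelled by two vertices of the same colour, and a weighting is safe if it meets a
condition at each label that does not depend on the weights chosen on the other side. No theorem
of~\cite{D} is used. The exchange of two colours on one side of a $4$-cycle, which we also need, goes
back to Kempe and Birkhoff~\cite{Bi}.

\section{Main Result}

All graphs are simple, and planar graphs are drawn in the sphere, so a cycle has two \emph{sides}. A
triangle is \emph{separating} if there are vertices on both of its sides. The \emph{cycle rank} $r(H)$ of a
graph $H$ is $|E(H)|-|V(H)|$ plus the number of components. If $w$ assigns weights to edges, then $w(H)$
denotes the total weight of the edges of $H$.

We begin with the bound in terms of the girth. For a connected graph $H$, let $\xi(H)$ be the minimum, over
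all spanning trees $T$, of the number of components of $H-E(T)$ with an odd number of edges.
Nebesk\'y~\cite{N} proved that
\[
\xi(H) = \max_{A \subseteq E(H)} \left( c(H-A)+b(H-A)-|A|-1 \right),
\]
where $c$ counts all components and $b$ counts the components of odd cycle rank.

\begin{lemma}
\label{girth}
Let $H$ be a planar graph with non-negative edge weights $w$, in which every cycle has weight at least
$g>0$. Then $H$ has a feedback vertex set of size at most $w(H)/g$.
\end{lemma}

\noindent {\bf Proof:} We may assume $H$ is connected. Note first that a connected graph with $e$ edges
has a vertex cover of size at most $\lceil e/2 \rceil$. Indeed, orient it arbitrarily, and while two
vertices have odd outdegree, reverse all edges of a path joining them. At the end, the vertices of
positive outdegree form such a cover.

Let $T$ be a spanning tree attaining $\xi(H)$. The graph $H-E(T)$ has $r(H)$ edges, so it has a vertex
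cover of size at most $(r(H)+\xi(H))/2$. This cover is a feedback vertex set of $H$.

Let $A$ attain the maximum in Nebesk\'y's formula, let $H_1,\ldots,H_c$ be the components of $H-A$, and let
$r_i=r(H_i)$. Since $r(H)=\sum_i r_i+|A|-c+1$, we have
\[
r(H)+\xi(H) = \sum_i r_i + b(H-A) \le \sum_{i \,:\, r_i>0} (r_i+1).
\]
If $r_i>0$, then $H_i$ has $r_i+1$ faces, and the boundary of each contains a cycle. An edge lies on at most
two faces, so $g(r_i+1) \le 2w(H_i)$. Therefore $r(H)+\xi(H) \le 2w(H)/g$.
\hfill $\Box$

\medskip
From now on, a colouring is a proper $4$-colouring. We write $G_{\alpha\beta}$ for the subgraph of $G$
induced by the colours $\alpha$ and $\beta$. A cycle is \emph{bichromatic} if it lies in one of these six
subgraphs, and a bichromatic cycle of length four is a \emph{ring}. Every ring is an induced cycle. If
there are no rings, then Lemma~\ref{girth} gives six feedback vertex sets of total size at most $(3n-6)/6$,
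and one of the six resulting forests has more than $5n/12$ vertices. However, rings cannot always be avoided,
as the octahedron shows. Our main result is that they do not affect the constant.

\begin{theorem}
\label{main}
Every planar graph $G$ with $n \ge 4$ vertices has a set $X$ of at most $(n-4)/6$ vertices such that
$V(G) \setminus X$ can be partitioned into two sets, each inducing a forest.
\end{theorem}

To prove this, we set aside some vertices of degree four, and then look for weights of total at most
$6(n-4)$ that give every remaining bichromatic cycle weight at least $12$. When a triangulation is cut along
a separating triangle, the vertices of that triangle must not be set aside. We therefore consider
triangulations in which an arbitrary set of faces is \emph{marked}.

A \emph{bipyramid} consists of a cycle of length at least four, its \emph{rim}, and two non-adjacent vertices
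joined to all vertices of the rim. A triangulation with at least five vertices is \emph{plain} if it has no
separating triangle and is not a bipyramid. A plain triangulation has minimum degree at least four. It has
no face with three vertices of degree four, since their other neighbours would form a triangle, and the graph
would be the octahedron.

A colouring is \emph{optimal} if the sum of the cycle ranks of the six graphs $G_{\alpha\beta}$ is minimum,
and subject to this, the number of rings is minimum. Optimal colourings exist by the four colour theorem.
An edge is \emph{idle} if it lies on no bichromatic cycle of $G$.

\begin{lemma}
\label{optimal}
Let $G$ be a plain triangulation with an optimal colouring.
\begin{enumerate}
\item
For every ring $Q$, one of the two colours of $Q$ occurs on every bichromatic cycle that has vertices on
both sides of $Q$.
\item
Every vertex of degree four is incident with at least two idle edges.
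\item
Let $v,v'$ be adjacent vertices of degree four, whose neighbours form the cycles $aya'v'$ and $ava'y'$,
respectively. If both cycles are rings, then $a$ and $a'$ have a common neighbour other than $y,v,v',y'$.
\end{enumerate}
\end{lemma}

\noindent {\bf Proof:} Let $Q=aba'b'$, where $a,a'$ have colour $\alpha$ and $b,b'$ have colour $\beta$.
Suppose two bichromatic cycles have vertices on both sides of $Q$, the first avoiding $\beta$ and the second
avoiding $\alpha$. On each side, the first contains a path from $a$ to $a'$ and the second contains a path
from $b$ to $b'$. These paths meet, so the cycles lie in $G_{\alpha\gamma}$ and $G_{\beta\gamma}$ for the
same colour $\gamma$. Let $\delta$ be the fourth colour. By planarity, neither side contains a path from $a$
to $a'$ in $G_{\alpha\delta}$ or a path from $b$ to $b'$ in $G_{\beta\delta}$.

Each of these four graphs is the union of two parts, one on each side of $Q$, which share two vertices and no
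edge. Its cycle rank is the sum of the ranks of the parts, plus one if the two vertices are connected in both
parts. Exchange $\gamma$ and $\delta$ on one side of $Q$. This does not change $G_{\alpha\beta}$,
$G_{\gamma\delta}$ or the collection of eight parts, but both extra terms disappear. This contradicts
optimality and proves the first statement.

Let $v$ have degree four. If its neighbours use three colours, then two of these occur only once, and the
corresponding edges are idle. Otherwise the neighbours form a ring $aba'b'$, and we may assume the colour of
$a$ is the one given by the first statement. A bichromatic cycle through $vb$ or $vb'$ would avoid this colour
and have vertices on both sides of the ring. Hence these two edges are idle.

For the third statement, let $a,a'$ have colour $\alpha$, let $y,v'$ have colour $\beta$, and let $v,y'$ have
colour $\gamma$. Recolour $v$ with the fourth colour $\delta$. The rank of $G_{\alpha\gamma}$ decreases by one,
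and that of $G_{\alpha\delta}$ increases by at most one. No other rank increases, since $v$ is isolated in
$G_{\gamma\delta}$ and is the only neighbour of $v'$ in $G_{\beta\delta}$. The ring $ava'y'$ is destroyed. By
optimality a new ring is created, and it must lie in $G_{\alpha\delta}$. Its fourth vertex is the required
common neighbour.
\hfill $\Box$

\medskip
Until the end of Lemma~\ref{patch}, we fix a plain triangulation $G$, a set of marked faces and an optimal
colouring. For each ring we also fix a colour as in Lemma~\ref{optimal}(1), and call the two vertices of the
ring with this colour its \emph{poles}.

A \emph{patch} is a connected subgraph $R$ of $G$ in which every face either is a face of $G$ or is bounded by
an induced $4$-cycle of $G$. Faces of the second kind are called \emph{holes}. Each hole carries a
\emph{label}, which is a pair of opposite vertices of its boundary. We require that these two vertices have
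the same colour, and that their only common neighbours in $R$ are the other two vertices of the hole. Thus
$G$ itself is a patch with no holes, and a patch that is just a $4$-cycle has two holes. Every patch is an
induced subgraph of $G$. By Euler's formula, a patch with $n$ vertices and $k$ holes has $3n-6-k$ edges.

A \emph{safe weighting} of a patch $R$ is a pair $(D,w)$ with the following properties.
\begin{enumerate}
\item[(S1)]
$D$ is an independent set of vertices of $R$. Each of them has degree four in $G$, and none lies on a hole or
a marked face.
\item[(S2)]
$w$ gives each edge of $R-D$ a weight in $[0,3]$, and every edge of a hole has weight $3$.
\item[(S3)]
Every bichromatic cycle in $R-D$ has weight at least $12$.
\item[(S4)]
If a path in $R-D$ joins the two vertices of a label and is contained in a bichromatic cycle of $G$, then it
has weight at least $6$.
\end{enumerate}
The \emph{total} of the weighting is $w(R-D)$.

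\begin{lemma}
\label{patch}
A patch $R$ with $n$ vertices, $k$ holes and $\mu$ marked faces has a safe weighting of total at most
$6(n+k-4)+3\mu$.
\end{lemma}

\noindent {\bf Proof:} We use induction on $n$. If $R$ is a $4$-cycle, then $k=2$ and we give each edge
weight $3$. So assume it is not.

Call a ring in $R$ \emph{inner} if it does not bound a hole. Let $Q$ be an inner ring, with poles $a,a'$ of
colour $\alpha$. Let $z_1,\ldots,z_m$ be the common neighbours of $a$ and $a'$ in $R$, in cyclic order with
indices modulo $m$, and let $K$ be the union of the paths $az_ia'$. Then $K$ divides the sphere into $m$ closed
discs, the \emph{sectors} of $Q$, where the $i$th sector is bounded by $az_ia'z_{i+1}$. Each side of $Q$ is
made up of sectors. The $i$th sector is \emph{trivial} if $z_i$ and $z_{i+1}$ are adjacent. This requires
$m \ge 3$, and since $G$ has no separating triangle, the sector then consists of the faces $az_iz_{i+1}$ and
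$a'z_iz_{i+1}$. Let $t$ be the number of non-trivial sectors. As $G$ is plain, $t \ge 1$. If $t=1$, we number
the vertices so that the $m$th sector is the non-trivial one. Then $z_2,\ldots,z_{m-1}$ have degree four in
$G$ and lie on no hole.

We will use the following observation.
\begin{itemize}
\item[$(*)$] A bichromatic cycle of $G$ that avoids the colour $\alpha$ lies in a single sector of $Q$, and this
sector is non-trivial.
\end{itemize}
Indeed, by the choice of the poles, the cycle has no vertex on one side of $Q$. Since $Q$ is induced, it has
no edge in some sector. After $a$ and $a'$ are deleted, the parts of $G$ in the other sectors form a chain in
which consecutive parts share one vertex, so the cycle lies in one of them. In a trivial sector this part
is a single edge.

We say $Q$ is \emph{reducible} if $t \ge 2$, or $t=1$ and the trivial sectors contain at least two marked
faces, or $t=1$ and one of $z_2,\ldots,z_{m-1}$ lies on no marked face.

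\medskip
\noindent {\bf Case 1.} Suppose some inner ring $Q$ is reducible. For each non-trivial sector, let $R_i$ be the
part of $R$ contained in it. The complement of the sector is a new hole of $R_i$, and we give it the label
$\{a,a'\}$. The holes of $R$ in the sector keep their labels. Then $R_i$ is a patch. It has fewer vertices
than $R$, which is clear for $m \ge 3$, and holds for $m=2$ because $Q$ is induced and does not bound a hole.
Let $R_i$ have $n_i$ vertices, $k_i$ holes and $\mu_i$ marked faces, and let $(D_i,w_i)$ be a safe weighting
given by induction.

Let $D$ be the union of the sets $D_i$. Give weight $3$ to the edges of $K$, weight $0$ to the edge
$z_iz_{i+1}$ of each trivial sector, and use $w_i$ in $R_i-D_i$. These rules agree by (S2). Summing over the
non-trivial sectors, we have $n=m+2+\sum (n_i-4)$ and $k=\sum (k_i-1)$. So the total is
\[
6m+\sum \left( w_i(R_i-D_i)-12 \right) \le 6(n+k-4)+12-6t+3\sum \mu_i .
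\]
This is small enough if $t \ge 2$, or if $t=1$ and $\sum \mu_i \le \mu-2$. Otherwise, add to $D$ one of
$z_2,\ldots,z_{m-1}$ that lies on no marked face, which decreases the total by $6$. All its neighbours are
in $K$, and no set $D_i$ meets $K$. Hence (S1) and (S2) hold. It remains to check (S3) and (S4).

\medskip
\noindent {\bf Case 1.1} Consider cycles and paths that avoid $\alpha$. By $(*)$, such a bichromatic cycle of
$R-D$ lies in some $R_j-D_j$, and has weight at least $12$. Let $P$ be a path as in (S4), for a hole in the
$i$th sector. By $(*)$, $P$ lies in some $R_j-D_j$, and we are done if $j=i$. If $j \neq i$, then these two
sectors share two vertices other than $a,a'$. So $m=2$ and the label is $\{z_1,z_2\}$. Since $a$ and $a'$ are
common neighbours of $z_1$ and $z_2$, the hole is bounded by $Q$, a contradiction.

\medskip
\noindent {\bf Case 1.2} Consider cycles and paths that use $\alpha$. They contain no edge $z_iz_{i+1}$. By a
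\emph{segment} of such a cycle or path, we mean a subpath of length at least two whose ends are its only
vertices in $K$. A segment lies in some $R_i-D_i$, and there are three possibilities for its ends.
\begin{itemize}
\item
If they are $a$ and $a'$, it has weight at least $6$, by (S4) for $R_i$.
\item
If they are $z_i$ and $z_{i+1}$, it forms a bichromatic cycle with $z_iaz_{i+1}$. So it has weight at least
$6$, by (S3) for $R_i$.
\item
If they are joined by an edge of $K$, it forms a bichromatic cycle with this edge. So it has weight at least $9$.
\end{itemize}

A bichromatic cycle of $R-D$ with at most one vertex in $K$ lies in some $R_i-D_i$. Any other is a union of
segments and edges of $K$. It contains two segments, or one segment and at least two edges of $K$, or one
segment of the third kind and one edge of $K$, or at least four edges of $K$. In each case its weight is at
least $12$.

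Let $P$ be a path as in (S4), for a hole in the $i$th sector. We are done if $P$ lies in $R_i$ or has a
segment. Otherwise, since both ends of $P$ are in $R_i$, it leaves $R_i$ and returns using only edges of $K$.
This takes at least two such edges, so $w(P) \ge 6$.

\medskip
\noindent {\bf Case 2.} Suppose no inner ring is reducible. We first bound the number of inner rings.

Let $Q$ be an inner ring. Then $t=1$, the trivial sectors contain exactly one marked face $F(Q)$, and all of
$z_2,\ldots,z_{m-1}$ lie on it. Hence $m \in \{3,4\}$. The two vertices of $Q$ other than the poles are not
adjacent, so by symmetry we may assume one of them is $z_1$. We call $z_1$ the \emph{tip} of $Q$. The set of
vertices on one side of $Q$ is $\{z_2\}$ or $\{z_2,z_3\}$. It consists of vertices of degree four on $F(Q)$,
and it determines $Q$. Also, $F(Q)$ is the only marked face containing $z_2$, and the edge $z_1z_2$ is idle
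by $(*)$.

We claim that distinct inner rings $Q,Q'$ have $F(Q) \neq F(Q')$. Otherwise this face has exactly two vertices
$v,v'$ of degree four. Let their neighbours form the cycles $aya'v'$ and $ava'y'$. Then $Q$ and $Q'$ are
among the cycles $aya'v'$, $ava'y'$ and $aya'y'$. If the third is a ring, then the other two are not. So we may
assume $Q=aya'v'$ and $Q'=ava'y'$, and $y,y'$ have different colours. The ring $Q'$ has vertices on both sides
of $Q$, so the poles of $Q$ are $a,a'$. Since $m \le 4$, their common neighbours in $R$ are just $y,v,v',y'$. By
Lemma~\ref{optimal}(3) they have another one in $G$, and it lies in a hole of $R$. As $v,v'$ lie on no hole,
this hole is bounded by $aya'y'$. Its label is not $\{a,a'\}$, because of the common neighbour $v$, and is not
$\{y,y'\}$, because their colours differ. This contradiction proves the claim. In particular, there are at
most $\mu$ inner rings.

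We now define the weighting, with $D=\emptyset$. An edge of $R$ is \emph{heavy} if it lies on a hole or an
inner ring. An edge $vu$ is \emph{lonely at $v$} if no other neighbour of $v$ in $R$ has the colour of $u$.
Each end $v$ of an edge contributes a \emph{share} to it. The share is $3/2$ if the edge is heavy. Otherwise
it is $0$ if the edge is idle or lonely at $v$, and $1$ if not. The weight of an edge is the sum of its two
shares.

Clearly (S1) and (S2) hold. If two edges of $R$ at $v$ lie on the same bichromatic cycle of $G$, then $v$
contributes at least $1$ to each. This gives (S3) for cycles of length at least six, and (S4) for paths of
length at least four. Any other cycle in (S3) is a ring. Any other path in (S4) has length two, so it lies on
the boundary of the hole. In both cases all edges are heavy. Thus the weighting is safe.

To bound the total, consider a vertex $v$ of degree $d$ in $R$. Let $h$ be the number of holes containing $v$,
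and $p$ the number of those whose label contains $v$. Let $s$ be the number of inner rings with tip $v$, and
$q$ the number of other inner rings containing $v$. We show that the sum $\sigma(v)$ of the shares contributed
by $v$ satisfies
\begin{equation}
\label{local}
\sigma(v) \le 2d-6+2h+p+q .
\end{equation}
The sums of $h$ and $p$ over all vertices are $4k$ and $2k$, and the sum of $q$ is at most $3\mu$. So
(\ref{local}) bounds the total by
\[
4(3n-6-k)-6n+10k+3\mu = 6(n+k-4)+3\mu ,
\]
as required.

Let $x$ be the number of edges to which $v$ contributes $0$. There are at most $2(h+q+s)$ heavy edges at $v$, so
\begin{equation}
\label{share}
\sigma(v) \le d+h+q-(x-s).
\end{equation}
Each inner ring with tip $v$ gives an idle edge $vz_2$, which is not heavy as $z_2$ lies on no hole. These
edges are distinct, since $z_2$ determines $F(Q)$ and hence $Q$. Therefore $x \ge s$, and (\ref{share}) implies
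(\ref{local}) when $d+h+p \ge 6$. We may assume $d+h+p \le 5$. As $d \ge h$, this gives $h \le 2$.

\medskip
\noindent {\bf Case 2.1} Suppose $h=0$. Then all faces at $v$ are faces of $G$, and $d \in \{4,5\}$.

If $d=4$, then $x \ge 2$ by Lemma~\ref{optimal}(2). Also $s=0$, for if $v$ were the tip $z_1$ of an inner ring,
its neighbour other than $a,z_2,a'$ would be adjacent to both poles, and the $m$th sector would be trivial. So
(\ref{share}) gives $\sigma(v) \le 2+q$.

If $d=5$, the colours of the neighbours in cyclic order have the form $\alpha,\gamma,\alpha,\gamma,\delta$. The
last edge is idle, so if $s=0$ then (\ref{share}) gives $\sigma(v) \le 4+q$. If $s>0$, then the idle edge
$vz_2$ lies between two edges to vertices of the same colour. So $v$ has exactly one more neighbour with the
colour of $z_2$, and the edge to it is idle as well. Now three edges at $v$ are idle, and $\sigma(v) \le 3$.

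\medskip
\noindent {\bf Case 2.2} Suppose $h=1$. The neighbours of $v$ form a path $u_1,\ldots,u_d$ whose ends lie on
the hole. The boundary of the hole is induced, so $d \ge 3$.

If $v$ is in the label, then $p=1$ and $d=3$. The edge $vu_2$ is lonely at $v$, so it lies on no ring of $R$
and is not heavy. Thus $\sigma(v)=3$, and (\ref{local}) holds.

Otherwise the label is $\{u_1,u_d\}$. Then $d=4$, since for $d=3$ the vertex $u_2$ would be a third common
neighbour of $u_1$ and $u_3$. As $u_1$ and $u_4$ have the same colour, both $vu_2$ and $vu_3$ are lonely at
$v$. Again $\sigma(v)=3$, and (\ref{local}) holds.

\medskip
\noindent {\bf Case 2.3} Suppose $h=2$. If $p \ge 1$, then $d=2$ and $\sigma(v)=3$, so (\ref{local}) holds.
Suppose $p=0$, so that the label of each of the two holes consists of neighbours of $v$. If $d=3$, all three
neighbours have the same colour, although two of them lie on a triangular face with $v$. If $d=2$, the holes
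have the same label. Its vertices have only two common neighbours, so the holes have the same boundary, and
$R$ is a $4$-cycle. Both are contradictions.

This proves (\ref{local}), and with it the lemma.
\hfill $\Box$

\medskip
We next remove the assumption that the triangulation is plain.

\begin{lemma}
\label{all}
Let $G$ be a triangulation with $n \ge 4$ vertices and $\mu$ marked faces. There exist a colouring of $G$, an
independent set $D$ of vertices of degree four lying on no marked face, and weights $w$ in $[0,3]$ on the edges
of $G-D$, such that every bichromatic cycle in $G-D$ has weight at least $12$, and $w(G-D) \le 6(n-4)+3\mu$.
\end{lemma}

\noindent {\bf Proof:} We use induction on $n$. If $G=K_4$, there is no bichromatic cycle and all weights can
be $0$. If $G$ is plain, apply Lemma~\ref{patch} with $R=G$.

\medskip
\noindent {\bf Case 1.} Suppose $G$ is a bipyramid, with a rim of length $m=n-2$. If $m$ is even, use two
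colours on the rim and a different colour on each of the other two vertices. The rim is the only bichromatic
cycle. Give its edges weight $3$ and all other edges weight $0$. The total is $3m \le 6(m-2)$.

If $m$ is odd, colour the two vertices off the rim with $\alpha$, one rim vertex with $\delta$, and the others
alternately with $\beta$ and $\gamma$. Give weight $3$ to the edges of $G_{\alpha\beta}$ and
$G_{\alpha\gamma}$, which contain all bichromatic cycles, and weight $0$ to the rest. The total is
$6(m-1)=6(n-4)+6$, which suffices if $\mu \ge 2$. If $\mu \le 1$, some vertex of colour $\beta$ or $\gamma$ lies
on no marked face. Putting it in $D$ decreases the total by $6$.

\medskip
\noindent {\bf Case 2.} Suppose $G$ has a separating triangle $T$. It divides $G$ into triangulations $G_1$
and $G_2$, with $n+3$ vertices in all. Mark the face $T$ in both, keep the other marks, and apply induction.
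After permuting colours, the two colourings agree on $T$. Let $D$ be the union of the two independent sets, which
avoid $T$. Give each edge of $T$ the larger of its two weights, and keep the weights of the other edges. The total
is at most $6(n+3-8)+3(\mu+2)=6(n-4)+3\mu$.

A bichromatic cycle of $G-D$ that lies in neither $G_1$ nor $G_2$ contains exactly two vertices of $T$, and
consists of one path on each side. Each path forms a bichromatic cycle with an edge of $T$, so each has weight at
least $9$.
\hfill $\Box$

\medskip
\noindent {\bf Proof of Theorem~\ref{main}:} Adding edges can only make the statement harder, so we may assume
$G$ is a triangulation. Apply Lemma~\ref{all} with no marked faces. The six graphs $G_{\alpha\beta}-D$ partition
the edges of $G-D$. By Lemma~\ref{girth}, they have feedback vertex sets $X_{\alpha\beta}$ whose sizes add up
to at most $6(n-4)/12=(n-4)/2$. There are three ways to split the four colours into two pairs. Hence we may name
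the colours so that $X=X_{\alpha\beta} \cup X_{\gamma\delta}$ has at most $(n-4)/6$ vertices. The graphs
$F_1=G_{\alpha\beta}-D-X$ and $F_2=G_{\gamma\delta}-D-X$ are disjoint induced forests, and they cover all
vertices outside $D \cup X$.

We add the vertices of $D$ one at a time, each to $F_1$ or $F_2$, keeping both of them induced forests. Let
$v \in D$ have neighbours $u_1,u_2,u_3,u_4$ in cyclic order. None of these is in $D$. They use at most three
colours, so we may assume $u_1$ and $u_3$ have the same colour. If $v$ has at most one neighbour in one of the
forests, add it to that forest. Otherwise $u_1,u_3$ lie in one forest and $u_2,u_4$ lie in the other. By
planarity, $G-v$ cannot contain disjoint paths from $u_1$ to $u_3$ and from $u_2$ to $u_4$. So in one of the
forests the two neighbours of $v$ lie in different components, and we add $v$ to it.

At the end, the two forests partition $V(G) \setminus X$.
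\hfill $\Box$

\begin{cor}
\label{forest}
Every planar graph with $n \ge 4$ vertices has an induced forest with at least $(5n+4)/12$ vertices, and hence
a feedback vertex set with at most $(7n-4)/12$ vertices.
\end{cor}

\noindent {\bf Proof:} The two forests in Theorem~\ref{main} together have at least $(5n+4)/6$ vertices. Take
the larger one.
\hfill $\Box$

\section{Remarks}

By Corollary~\ref{forest} and the examples in~\cite{J}, the infimum of $a(G)/|V(G)|$ over planar graphs lies
between $5/12$ and $15/31$. We have no reason to think that the lower bound is exact. It comes from allowing
bichromatic cycles of length six at no extra cost, while optimality of the colouring is used only at cycles of
length four. A better constant might be obtained by cutting along bichromatic $6$-cycles as well, but this
would need a larger set of labels.

The argument counts vertices, and gives no control over which vertices are deleted. It therefore does not
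improve the constant $2/5$ when the vertices have arbitrary weights, for which Borodin's theorem still applies.

\end{document}
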